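\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,euscript,enumerate}
\usepackage[matrix,arrow]{xy}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\dfn}{\textbf}
\newcommand{\cA}{{\EuScript A}}
\newcommand{\cB}{{\EuScript B}}
\newcommand{\cC}{{\EuScript C}}
\newcommand{\cE}{{\EuScript E}}
\newcommand{\cG}{{\EuScript G}}
\newcommand{\cJ}{{\EuScript J}}
\newcommand{\cK}{{\EuScript K}}
\newcommand{\cM}{{\EuScript M}}
\newcommand{\cN}{{\EuScript N}}
\newcommand{\cP}{{\EuScript P}}
\newcommand{\cS}{{\EuScript S}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Bic}{\mathrm{Bic}}
\newcommand{\Set}{\mathrm{Set}}
\newcommand{\sSet}{\mathrm{sSet}}
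\newcommand{\Mo}{\mathsf{M}}
\newcommand{\Ep}{\mathsf{E}}
\newcommand{\ra}{\rightarrow}
\newcommand{\pp}{\mathbin{\square}}
\DeclareMathOperator{\Pre}{Pre}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Homotopy theories and model categories]{Homotopy theories determine model categories, unless factorizations are functorial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide whether an arbitrary model category is determined, up to Quillen equivalence, by its underlying $\infty$-category. If model categories are required to have functorial factorizations then it is not, even in the stable case. If they are not so required then it is, and in fact inverting the Quillen equivalences gives the $\infty$-category of all locally small, complete and cocomplete $\infty$-categories. In the second sense every model category is Quillen equivalent to a proper simplicial one.
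\end{abstract}

\maketitle

\section{Introduction}

Dugger showed in \cite{D2} that a combinatorial model category can always be described by generators and relations. Together with work of Simpson \cite{Si} and Lurie \cite[A.3.7]{L}, this implies that a combinatorial model category $\cM$ is determined up to Quillen equivalence by its underlying $\infty$-category $L\cM$. Pavlov \cite{P} went on to prove that inverting the Quillen equivalences between combinatorial model categories yields the $\infty$-category of presentable $\infty$-categories. These results all start from a set of generators. Here we ask what is true without one.

Two definitions of model category are in common use:
\begin{enumerate}[(1)]
\item the factorizations are only required to exist, as in \cite{L};
\item the factorizations are required to be functorial, as in \cite{Ho} and \cite{Hi}.
\end{enumerate}
For combinatorial model categories there is no difference, and the choice is usually treated as a matter of convenience. In general it decides the answer to our question. With definition (2) the $\infty$-category loses information:

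\begin{thm}\label{th:fun}
There are two stable model categories, with functorial factorizations and with all objects cofibrant and fibrant, which have equivalent underlying $\infty$-categories but are not connected by any zig-zag of Quillen equivalences between model categories with functorial factorizations.
\end{thm}

With definition (1), which we adopt from now on, it loses nothing. Let $\Mod$ be the $(2,1)$-category of all model categories, left Quillen functors and natural isomorphisms. Let $\Bic$ be the $\infty$-category of locally small, complete and cocomplete $\infty$-categories and left adjoint functors.

\begin{thm}\label{th:main}
The functor $L\colon\Mod\ra\Bic$ exhibits $\Bic$ as the $\infty$-categorical localization of $\Mod$ at the Quillen equivalences.
\end{thm}

\begin{cor}\label{co:main}
Let $\cM$ and $\cN$ be any model categories.
\begin{enumerate}[(i)]
\item $\cM$ and $\cN$ are connected by a zig-zag of Quillen equivalences if and only if $L\cM\simeq L\cN$.
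\item Every left adjoint $L\cM\ra L\cN$ is induced by a zig-zag of left Quillen functors whose backward arrows are Quillen equivalences.
\item $\cM$ is Quillen equivalent to a proper simplicial model category.
\end{enumerate}
\end{cor}

Whether every model category is Quillen equivalent to a simplicial one is a question of Hovey \cite[Chap.~8]{Ho}. Dugger proved this for left proper cellular and for combinatorial model categories \cite{D1,D2}, and Rezk, Schwede and Shipley proved it under a realization axiom \cite{RSS}. Raptis and Rosick\'y \cite{RR} extended presentations to further cofibrantly generated model categories, and Arakawa \cite{A} recently proved a symmetric monoidal version of Pavlov's theorem. The closest result that needs no generators is Szumi\l o's comparison of cofibration categories with cocomplete $\infty$-categories \cite{Sz}, which involves neither fibrations nor adjoints. Part (iii) above answers Hovey's question for definition (1). We do not know the answer for definition (2), which is the one in his book.

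Here is the idea behind Theorem~\ref{th:main}. Suppose one allows model structures on $\infty$-categories, as in Mazel-Gee's work \cite{M1}. Then $L\cM$ with its trivial model structure is a model for the same homotopy theory as $\cM$, and a zig-zag between the two can be written down directly (\ref{pr:T}). The task is to turn it into a zig-zag of ordinary model categories. For this we show that every bicomplete $\infty$-category $\cC$ has a `perfect model', a model category so close to $\cC$ that every model structure on $\cC$ lifts to it. Perfect models are built in small pieces, by alternately adjoining limits and colimits. This pattern comes from Joyal's free bicompletions \cite{J}, and most of the work lies in controlling the homotopy types of the new objects.

\subsection{Overview}
Section 2 collects what we need about model structures on $\infty$-categories, and section 3 proves Theorem~\ref{th:fun}. Perfect models are defined in section 4. In section 5 we deduce Theorem~\ref{th:main} and its corollary from their existence. The last three sections construct them: section 6 sets up a small object argument, section 7 explains how to enlarge a small category while keeping that argument available, and section 8 runs the induction.

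\subsection{Notation}
Fix an inaccessible cardinal $\Omega$, and call a set small if it has cardinality less than $\Omega$. A category or $\infty$-category is \dfn{bicomplete} if it is locally small, has at most $\Omega$ equivalence classes of objects, and has small limits and colimits. Model categories are assumed bicomplete. Quillen equivalences point in the direction of the left adjoint.

We write $\hom$ for the simplicial sets of maps in a simplicial category, and $\Map$ for mapping spaces in an $\infty$-category. A simplicial category is regarded as an $\infty$-category by applying $\mathrm{Ex}^\infty$ to each $\hom$ and taking the coherent nerve. If a functor from a full subcategory to an $\infty$-category extends up to equivalence then it extends strictly, and we use this without comment.

\section{Model structures on $\infty$-categories}

This section recalls some published results and gives two constructions. The second of them connects $\cM$ with $L\cM$.

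\medskip

A \dfn{model $\infty$-category} \cite{M1} is a bicomplete $\infty$-category with three classes of maps satisfying the usual two-out-of-three, retract, lifting and factorization axioms. The lifting axiom asks that the space of diagonal fillers be nonempty. Left Quillen functors are defined as usual, and we obtain an $\infty$-category $\Mod_\infty$ with $\Mod$ as a full subcategory. Every bicomplete $\infty$-category has a \dfn{trivial} model structure, in which all maps are cofibrations and fibrations.

For a model $\infty$-category $\cC$, let $L\cC$ be the localization of its subcategory of cofibrant objects at the weak equivalences. We use the following facts.
\begin{enumerate}[(1)]
\item $L\cC$ is equivalent to the localization of all of $\cC$. Left Quillen functors preserve weak equivalences between cofibrant objects, so $L$ is a functor, and it takes left Quillen functors to left adjoints \cite[Section 1.1]{M2}.
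\item For a model category $\cM$, the $\infty$-category $L\cM$ is bicomplete, and $L(\cM^{[1]})\simeq(L\cM)^{[1]}$ \cite[Sections 7.7 and 7.9]{Ci}.
\item If $\cM$ is simplicial then $L\cM$ is equivalent to the simplicial category of cofibrant-fibrant objects \cite{DK}.
\end{enumerate}
A map in $\Mod_\infty$ is called a Quillen equivalence if $L$ inverts it. In $\Mod$ this is the usual notion.

\begin{lemma}\label{le:rezk}
Let $\cA\ra\cB$ be a functor of $\infty$-categories. If all fibers of the functors $\Fun([n],\cA)\ra\Fun([n],\cB)$ are weakly contractible, then $\cB$ is the localization of $\cA$ at the class $W$ of maps which become invertible in $\cB$.
\end{lemma}

\begin{proof}
The Rezk nerve of $(\cA,W)$ is the simplicial space whose $n$th term is the classifying space of $\Fun([n],\cA)\times_{\Fun([n],\cB)}\Fun([n],\cB)^\simeq$. By hypothesis this term is $\Fun([n],\cB)^\simeq$, so the Rezk nerve is the complete Segal space of $\cB$. By \cite[Thm.~3.8]{M3} the complete Segal space generated by the Rezk nerve is that of $\cA[W^{-1}]$.
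\end{proof}

\subsection{Induced model structures}
Call a functor $r\colon\cA\ra\cB$ of bicomplete $\infty$-categories a \dfn{projection} if it has a fully faithful left adjoint $\ell$ and a fully faithful right adjoint. A map $a\ra a'$ is \dfn{cocartesian} if $a\amalg_{\ell ra}\ell ra'\ra a'$ is an equivalence. The next lemma is a simple case of the familiar model structures on bifibrations (compare \cite{HP}).

\begin{lemma}\label{le:ind}
Let $r\colon\cA\ra\cB$ be a projection. A model structure on $\cB$ induces two model structures on $\cA$, with weak equivalences detected by $r$:
\begin{enumerate}[(i)]
\item the \dfn{minimal} one, whose fibrations are detected by $r$ and whose cofibrations are the cocartesian maps over cofibrations;
\item the \dfn{maximal} one, whose cofibrations are detected by $r$.
\end{enumerate}
For both of them, $r$ and $\ell$ are left Quillen equivalences.
\end{lemma}

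\begin{proof}
Every map $ra\ra b$ has a cocartesian lift starting at $a$. If $i$ is cocartesian, the fillers of a square from $i$ to $p$ are the same as the fillers of its image in $\cB$. This gives the factorization and lifting axioms in (i), and the other axioms are clear. Part (ii) is dual. In both cases $r$ and $\ell$ preserve cofibrations and weak equivalences, $r\ell$ is the identity, and the counit $\ell r\ra\mathrm{id}$ is a weak equivalence.
\end{proof}

\begin{prop}\label{pr:T}
There is a functor $T\colon\Mod\ra\Mod_\infty$ with natural Quillen equivalences
\[ \cM\longrightarrow T\cM\longleftarrow L\cM, \]
where $L\cM$ has the trivial model structure. The two induced natural transformations $L\cM\ra LT\cM$ are homotopic.
\end{prop}

\begin{proof}
Let $\cM^\sharp$ be the category of arrows in $\cM$. Declare a map $(m\ra x)\ra(m'\ra x')$ to be a fibration if $x\ra x'$ is one, a cofibration if $x\amalg_m m'\ra x'$ is one, and a weak equivalence if $x\ra x'$ is one and $m\ra m'$ is an \emph{isomorphism}. This is a model structure. The two factorizations come from factoring $x\ra x'$ and $x\amalg_m m'\ra x'$. In either lifting problem the lift on sources is forced, and what remains is a lifting problem in $\cM$.

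Put $T\cM=L(\cM^\sharp)$. Source and target induce functors $s\colon T\cM\ra\cM$ and $t\colon T\cM\ra L\cM$. Call a map $f$ in $T\cM$ a cofibration if $sf$ is a cofibration, a weak equivalence if $tf$ is invertible, and a fibration if it has the right lifting property for trivial cofibrations.

Every cofibration of $T\cM$ is represented by a cofibration $i\colon(a\ra b)\ra(a'\ra b')$ between cofibrant objects of $\cM^\sharp$. Here $a\ra a'$ is a cofibration, and hence so is $b\ra b'$. The latter is trivial if $i$ is a weak equivalence in $T\cM$. If $p$ is a map between fibrant objects of $\cM^\sharp$, then every square from $i$ to $p$ in $T\cM$ comes from a square in $\cM^\sharp$. This follows from fact (2), as $i$ is cofibrant and $p$ is fibrant in the projective structure on $(\cM^\sharp)^{[1]}$.

Now represent an arbitrary map of $T\cM$ by a map $(m\ra x)\ra(m'\ra x')$ between fibrant objects. First factor $m\ra m'$ as a cofibration $m\ra m''$ followed by a trivial fibration. The map $(m''\ra x')\ra(m'\ra x')$ is a weak equivalence in $T\cM$, and it lifts against every $i$ as above. This gives one factorization.

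For the other, factor $x\ra x'$ as a trivial cofibration $x\ra x''$ followed by a fibration. Then factor $m\ra m'\times_{x'}x''$ as a cofibration $m\ra m''$ followed by a trivial fibration. The map $(m\ra x)\ra(m''\ra x'')$ is a trivial cofibration in $T\cM$. The map $(m''\ra x'')\ra(m'\ra x')$ lifts against $i$ whenever $b\ra b'$ is trivial: choose $b'\ra x''$ first, and then $a'\ra m''$. The remaining lifting axiom follows by the retract argument, so $T\cM$ is a model $\infty$-category.

A left Quillen functor $\cM\ra\cN$ induces one $\cM^\sharp\ra\cN^\sharp$. The resulting left adjoint $T\cM\ra T\cN$ is left Quillen, by our description of the cofibrations and trivial cofibrations. The functors $m\mapsto(m=m)$ and $x\mapsto(\emptyset\ra x)$ are left Quillen functors into $\cM^\sharp$, for the trivial and for the given model structure on $\cM$ respectively. Applying $L$ yields natural left adjoints $\cM\ra T\cM\leftarrow L\cM$, which preserve cofibrations and weak equivalences.

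Finally, $LT\cM$ is the localization of the arrow category at the maps which are weak equivalences on targets. The natural map $(m\ra x)\ra(x=x)$ shows that $t$ identifies this with $L\cM$, so both of our functors are Quillen equivalences. The natural map $(\emptyset\ra x)\ra(x=x)$, for $x$ cofibrant, gives the required homotopy.
\end{proof}

\section{The case of functorial factorizations}

In this section we prove Theorem~\ref{th:fun}. When factorizations are functorial, a zig-zag of Quillen equivalences gives an actual functor from one end to the other. We obstruct such a functor by a counting argument of Isbell and Freyd \cite{F}. Call a category \dfn{concrete} if it has a faithful functor to small sets.

\medskip

Fix a finite field $k$. Let $\cA$ be the category of diagrams of small vector spaces $(V\ra V_\alpha)_{\alpha<\Omega}$ in which $V\ra V_\alpha$ is an isomorphism for all but a small set of $\alpha$. A map out of such a diagram is determined by a small set of its components. So $\cA$ is a bicomplete abelian category, with limits and colimits formed objectwise.

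Let $\cA_0$ be the full subcategory where all the maps $V\ra V_\alpha$ are injective. It is closed under products and subobjects. It is reflective: divide by the subobject generated by the kernels of the maps $V\ra V_\alpha$. Its objects are projective in $\cA$, since one can choose a lift on $V$ and then extend it over each $V_\alpha$. Every object of $\cA$ is a quotient of one in $\cA_0$, obtained by replacing $V_\alpha$ with $V\oplus V_\alpha$ whenever $V\ra V_\alpha$ is not an isomorphism.

\begin{lemma}\label{le:conc}
The category $\cA_0$ is concrete, and $\cA$ is not.
\end{lemma}

\begin{proof}
The colimit of a diagram in $\cA_0$ is a small vector space in which $V$ and all the $V_\alpha$ embed. This gives a faithful functor.

Let $K\in\cA$ be the constant diagram $k$. Let $u_\alpha\colon U_\alpha\ra K$ be the subobject which is $k$ in position $\alpha$ and zero elsewhere, and let $q_\alpha$ be its cokernel. Then $q_\beta u_\alpha=0$ if and only if $\alpha=\beta$. If $\Gamma$ were a faithful functor to small sets, $\Gamma q_\beta$ would coequalize $\Gamma u_\alpha$ and $\Gamma 0$ exactly when $\alpha=\beta$. The maps $\Gamma q_\beta$ would then define $\Omega$ different equivalence relations on the small set $\Gamma K$, which is impossible.
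\end{proof}

\subsection{The two model categories}
Let $\cM$ be the category of unbounded chain complexes in $\cA$. It has a stable model structure whose weak equivalences, cofibrations and fibrations are the chain homotopy equivalences, the degreewise split monomorphisms and the degreewise split epimorphisms \cite[Ex.~3.4]{CH}. Mapping cylinders and mapping path complexes give functorial factorizations $X\ra Z\ra Y$. In both, the graded object $Z$ is naturally a finite sum of shifts of $X$ and $Y$.

An object of $\cN$ is a complex $X\in\cM$ together with a graded object $\tilde X$ of $\cA_0$ and an epimorphism of graded objects $\tilde X\ra X$. A map consists of a chain map $X\ra Y$ and a compatible graded map $\tilde X\ra\tilde Y$. Call it
\begin{itemize}
\item a weak equivalence if $X\ra Y$ is one;
\item a cofibration if $X\ra Y$ is one and $\tilde X\ra\tilde Y$ is a split monomorphism;
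\item a fibration if $X\ra Y$ is one and $\tilde X\ra X\times_Y\tilde Y$ is an epimorphism.
\end{itemize}

\begin{prop}\label{pr:N}
$\cN$ is a model category with functorial factorizations, all of its objects are cofibrant and fibrant, and the forgetful functor induces an equivalence $L\cN\simeq L\cM$.
\end{prop}

\begin{proof}
To form a limit in $\cN$, take the limits $\tilde X\ra X$ of the two components. Then replace $X$ by the largest subcomplex contained in the image of $\tilde X$, and replace $\tilde X$ by the preimage of this subcomplex. To form a colimit, take the colimits $\tilde X\ra X$ in $\cA$. Then replace $\tilde X$ by its reflection $\tilde X/R$ into $\cA_0$, and divide $X$ by the subcomplex generated by the image of $R$. So $\cN$ is bicomplete.

The two-out-of-three and retract axioms are clear. Given a lifting problem from a cofibration $A\ra B$ to a fibration $X\ra Y$, one of which is trivial, first solve it in $\cM$. It remains to lift $\tilde B\ra X\times_Y\tilde Y$ to $\tilde X$, extending a given lift on $\tilde A$. This is possible because $\tilde A$ is a summand of $\tilde B$ with projective complement.

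To factor a map, let $X\ra Z\ra Y$ be either of the factorizations in $\cM$. Let $\bar Z$ be the corresponding sum of shifts of $\tilde X$ and $\tilde Y$, with its epimorphism to $Z$, and put
\[ \tilde Z=\tilde X\oplus(\bar Z\times_Y\tilde Y). \]
This is a graded object of $\cA_0$, it has $\tilde X$ as a summand, and it maps onto $Z\times_Y\tilde Y$ and hence onto $Z$. So $\tilde Z\ra Z$ gives the required factorization, functorially. Every object is cofibrant and fibrant by definition.

A chain of $n$ maps in $\cM$ lifts to $\cN$, because $\cA_0$ provides enough projectives. The category of its lifts has binary products, given objectwise by $\tilde X\times_X\tilde X'$, and so it is weakly contractible. By Lemma~\ref{le:rezk} the functor $\cN\ra\cM$ is a localization. As it detects weak equivalences, $L\cN\simeq L\cM$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:fun}]
Suppose that $\cM$ and $\cN$ are connected by a zig-zag of the stated kind. Precompose each left adjoint pointing towards $\cN$ with a cofibrant replacement functor, and each right adjoint pointing towards $\cN$ with a fibrant replacement functor. The composite is a functor $\cM\ra\cN$ which preserves weak equivalences and induces an equivalence of homotopy categories.

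Complexes concentrated in degree zero form a copy of $\cA$ in $\cM$ which maps faithfully to the homotopy category. Hence $\cA\ra\cM\ra\cN$ is faithful. But $\cN$ is concrete, because $\cA_0$ is concrete and a map in $\cN$ is determined by $\tilde X\ra\tilde Y$. This contradicts Lemma~\ref{le:conc}.
\end{proof}

\section{Perfect models}

We now turn to Theorem~\ref{th:main}. This section defines perfect models and shows that model structures lift to them. The definition is suggested by Rezk's description of properness in terms of over- and undercategories \cite{R}.

\medskip

Let $\cE$ be a simplicial category and $h\colon\cE\ra\cC$ a functor to an $\infty$-category. For maps $i\colon A\ra B$ and $p\colon X\ra Y$ in $\cE$ put
\[ \Sq(i,p)=\hom(A,X)\times_{\hom(A,Y)}\hom(B,Y), \]
and let $\Sq(hi,hp)$ be the corresponding homotopy pullback of mapping spaces in $\cC$. We write $i\pitchfork p$ if the square
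\[ \xymatrix{ \hom(B,X)\ar[r]\ar[d] & \Map(hB,hX)\ar[d]\\ \Sq(i,p)\ar[r] & \Sq(hi,hp)} \]
is a homotopy pullback and its left side is a Kan fibration. So every square from $i$ to $p$ has the same space of fillers in $\cE$ as in $\cC$.

This relation is preserved by retracts and by composition in either variable. Indeed, the vertical maps for a composite $A\ra B\ra B'$ factor as those for $B\ra B'$ followed by base changes of those for $A\ra B$.

\begin{defn}\label{de:perf}
A \dfn{perfect model} of a bicomplete $\infty$-category $\cC$ consists of a simplicial category $\cE$ which is bicomplete in the enriched sense, a functor $h\colon\cE\ra\cC$ preserving initial and terminal objects, and two classes of maps in $\cE$, called cofibrations and fibrations and closed under retracts, such that:
\begin{enumerate}[(P1)]
\item $i\pitchfork p$ for every cofibration $i$ and fibration $p$;
\item for every $f\colon X\ra Y$ in $\cE$, every factorization $hX\ra c\ra hY$ of $hf$ is equivalent to the image of a factorization of $f$ as a cofibration followed by a fibration.
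\end{enumerate}
\end{defn}

\begin{prop}\label{pr:perf}
Let $h\colon\cE\ra\cC$ be a perfect model.
\begin{enumerate}[(i)]
\item $\cE$ is a proper simplicial model category whose weak equivalences are the maps inverted by $h$, and $h$ induces $L\cE\simeq\cC$.
\item Every model structure on $\cC$ lifts to the underlying category of $\cE$. The weak equivalences are detected by $h$, and the (co)fibrations are those (co)fibrations of $\cE$ which $h$ takes to (co)fibrations. For these two structures $h$ preserves cofibrant objects and induces $L\cE\simeq L\cC$.
\item If $r\colon\cC\ra\cB$ is a functor to a bicomplete ordinary category, then the functor of comma categories $(\cB\downarrow rh)\ra(\cB\downarrow r)$ is a perfect model, with cofibrations and fibrations detected in $\cE$.
\end{enumerate}
\end{prop}

\begin{proof}
For the classes in (ii), the lifting axiom follows from (P1) and the factorization axiom from (P2). The other axioms are clear.

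The structure in (i) is the lift of the trivial one. It is simplicial by (P1), since the spaces of fillers in $\cC$ are contractible when $hi$ or $hp$ is invertible. Applying (P1) to $\emptyset\ra B$ and $X\ra *$ shows that $h$ is fully faithful on cofibrant-fibrant objects. Applying (P2) to $\emptyset\ra *$ shows that it is essentially surjective on them. So $h$ is a localization, which also proves the last assertion of (ii).

Let $A'\ra B'$ be a pushout of a cofibration $A\ra B$. By (P2) any map $hA'\ra c$ comes from a map $A'\ra X$ with $X$ fibrant. The extensions of this map over $B'$ are the same as the extensions of $A\ra X$ over $B$. By (P1) we get $\Map_{hA'/}(hB',c)\simeq\Map_{hA/}(hB,c)$. Thus $h$ preserves the pushout, and $\cE$ is left proper. Right properness is dual.

In (iii) the objects are triples $(b,e,b\ra rhe)$, and $\cB$ is enriched discretely. Weighted colimits are formed componentwise. The weighted limit of a diagram $(b_j,e_j)$ has components $e=\lim e_j$ and $\lim b_j\times_{\lim rhe_j}rhe$, and the same formulas apply to $(\cB\downarrow r)$. The simplicial set of maps from $(b,e)$ to $(b',e')$ is the disjoint union, over all maps $b\ra b'$, of those components of $\hom(e,e')$ which satisfy a condition on their image in $\Map(he,he')$. The same condition describes the mapping spaces of $(\cB\downarrow r)$. So (P1) and (P2) are inherited from $\cE$.
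\end{proof}

The next result is proved in sections 6--8, and we assume it until then.

\begin{prop}\label{pr:exist}
Every bicomplete $\infty$-category has a perfect model.
\end{prop}

\section{Strictifying diagrams}

In this section we prove Theorem~\ref{th:main}. Perfect models are not functorial, so they cannot be applied directly to a diagram. We get around this by replacing the diagram with a family of model structures on a single $\infty$-category.

\medskip

For a finite poset $D$ and a diagram $X\colon D\ra\Bic$, let $\Lift(X)$ be the fiber of $\Fun(D,\Mod)\ra\Fun(D,\Bic)$ over $X$. Its objects are diagrams of model categories $\cM_\bullet$ with an equivalence $L\cM_\bullet\simeq X$. Its maps are natural Quillen equivalences compatible with these.

\begin{prop}\label{pr:strict}
Let $\cC_\bullet\colon D\ra\Mod_\infty$ be a diagram with an equivalence $L\cC_\bullet\simeq X$. Let $D_0\subseteq D$ be a downward closed subset such that $\cC_d$ is an ordinary category for $d\in D_0$. Then there is an object of $\Lift(X)$ whose restriction to $D_0$ lies in the same component of $\Lift(X|D_0)$ as $\cC_\bullet|D_0$.
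\end{prop}

\begin{proof}
The underlying diagram of left adjoints classifies a fibration over $D$ which is both cartesian and cocartesian. For $D'\subseteq D$ let $\cS(D')$ be its $\infty$-category of sections over $D'$. This is bicomplete, with limits and colimits formed objectwise. Restriction to a subset of $D'$ is a projection, whose adjoints are the relative Kan extensions of \cite[4.3.2]{L}.

Let $\cS_d$ be $\cS(D_{\le d})$, with the maximal model structure induced by evaluation $\cS_d\ra\cC_d$. If $D'$ is downward closed and contains $d$, let $\cS(D')^d$ be $\cS(D')$ with the minimal model structure induced by restriction to $\cS_d$.

The right adjoint of evaluation identifies $\cC_d$ with the cartesian sections in $\cS_d$. Restriction preserves cartesian sections, and on them it recovers the diagram of right adjoints of $\cC_\bullet$. Passing to left adjoints we obtain maps
\begin{equation}\label{eq:zig}
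\cC_d\longleftarrow\cS_d\longrightarrow\cS(D')^d
\end{equation}
which are natural in $d\in D'$, and the transition maps on the right are identity functors. For $d\le d'$ the transition map $\cS_d\ra\cS_{d'}$ is left Quillen, since it covers $\cC_d\ra\cC_{d'}$. So its right adjoint preserves fibrations and trivial fibrations, and therefore the identity $\cS(D')^d\ra\cS(D')^{d'}$ is left Quillen too. Both maps in (\ref{eq:zig}) are Quillen equivalences by Lemma~\ref{le:ind}.

Choose a perfect model $h\colon\cE\ra\cS(D)$, and let $\cE^d$ be the lift of the model structure $\cS(D)^d$. The identity functors make $\cE^\bullet$ a diagram in $\Mod$. Together with (\ref{eq:zig}), the functor $h$ gives an equivalence $L\cE^\bullet\simeq X$. This is our object of $\Lift(X)$.

Now let $d$ range over $D_0$. Then $\cS_d$ and $\cB=\cS(D_0)$ are ordinary categories. Let $r\colon\cS(D)\ra\cB$ be restriction, with left adjoint $\ell$. The structure $\cS(D)^d$ is the minimal one induced from $\cB^d$, and (\ref{eq:zig}) for $D$ is (\ref{eq:zig}) for $D_0$ followed by $\ell$. So it suffices to connect $\cB^\bullet$ to $\cE^\bullet$ compatibly with $\ell$ and $h$.

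The functor $(\cB\downarrow r)\ra\cB$ taking $(b,x)$ to $b$ is a projection, with adjoints $b\mapsto(b,\ell b)$ and $b\mapsto(b,*)$. Give $(\cB\downarrow r)$ the minimal structure induced from $\cB^d$, and let $\cG^d$ be its lift to the perfect model $(\cB\downarrow rh)$. Consider the forgetful functors
\[ \cB^d\longleftarrow\cG^d\longrightarrow\cE^d. \]
They are natural in $d$, and have right adjoints $b\mapsto(b,*)$ and $e\mapsto(rhe,e)$. The first is a Quillen equivalence by (\ref{le:ind}) and (\ref{pr:perf}). The second is left Quillen, because for a cofibration $(b,e)\ra(b',e')$ the map $he\ra he'$ is a pushout of $\ell b\ra\ell b'$. Finally the natural map $\ell b\ra he$, which does not depend on $d$, is an equivalence when $(b,e)$ is cofibrant. Hence the two composites $L\cG^\bullet\ra L\cS(D)^\bullet$ agree. This shows that the second functor is a Quillen equivalence, and it gives the required compatibility.
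\end{proof}

\begin{prop}\label{pr:contr}
For every finite poset $D$ and every $X\colon D\ra\Bic$, the $\infty$-category $\Lift(X)$ is weakly contractible.
\end{prop}

\begin{proof}
Applying (\ref{pr:strict}) to $X$, with trivial model structures and $D_0=\emptyset$, shows that $\Lift(X)$ is nonempty.

Let $\cM_\bullet$ and $\cN_\bullet$ be two of its objects, and let $\Lambda$ be the poset $0\ra1\leftarrow2\ra3\leftarrow4$. Proposition~\ref{pr:T} gives a diagram
\[ \cM_\bullet\ra T\cM_\bullet\leftarrow X\ra T\cN_\bullet\leftarrow\cN_\bullet \]
of shape $D\times\Lambda$ in $\Mod_\infty$. Its image under $L$ is equivalent to the pullback of $X$ to $D\times\Lambda$. By the last sentence of (\ref{pr:T}), the equivalence can be taken to restrict to the given ones at the two ends. Apply (\ref{pr:strict}) with $D_0=D\times\{0,4\}$. The result is a zig-zag in $\Lift(X)$ whose ends lie in the components of $\cM_\bullet$ and $\cN_\bullet$. So $\Lift(X)$ is connected.

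For any finite poset $K$, the $\infty$-category $\Fun(K,\Lift(X))$ consists of the lifts of the pullback of $X$ to $K\times D$, and so it too is connected. Thus every functor $K\ra\Lift(X)$ is null-homotopic. Every map $\partial\Delta^n\ra\mathrm{Ex}^\infty\Lift(X)$ comes from such a functor, because an iterated subdivision of $\partial\Delta^n$ is the nerve of a finite poset.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Combine (\ref{pr:contr}) for $D=[n]$ with Lemma~\ref{le:rezk}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:main}]
Part (i) is the connectedness of $\Lift(X)$ when $D$ is a point. For (ii), lift the given left adjoint using $D=[1]$, and then connect the two ends of the lift to $\cM$ and $\cN$ using $D=[0]$. For (iii), apply (i) to $\cM$ and a perfect model of $L\cM$.
\end{proof}

\section{Cell sequences}

The rest of the paper proves Proposition~\ref{pr:exist}, so fix a bicomplete $\infty$-category $\cC$. In this section we set up a small object argument which keeps track of a functor to $\cC$.

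\medskip

Let $Q$ be a small simplicial category and $h\colon Q\ra\cC$ a functor. Let $\Pre(Q)$ be the category of simplicial presheaves, with Yoneda embedding $y$. Its injective model structure is proper and simplicial, and presents the $\infty$-category $\cP(Q)$ of presheaves of spaces \cite[4.2.4.4]{L}. Pushouts along monomorphisms and filtered colimits are homotopy colimits. Let $H\colon\cP(Q)\ra\cC$ be the colimit-preserving extension of $h$. Its right adjoint is $h^*c=\Map(h-,c)$. We write $\partial_n$ for $\partial\Delta^n\ra\Delta^n$ and $\pp$ for the pushout-product. Unless we say otherwise, colimits are formed in $\Pre(Q)$.

An \dfn{orthogonality class} is a full subcategory $\cK\subseteq\Pre(Q)$ which contains the representables and consists of those $X$ for which $\hom(\sigma,X)$ is an isomorphism for all $\sigma$ in some small set of maps $\Sigma$. It is closed under weighted limits and sufficiently filtered colimits, and it has a simplicial reflection $\rho\colon\Pre(Q)\ra\cK$. Fix such a class. A map is \dfn{negligible} if it is inverted by both $\rho$ and $H$. Negligible maps satisfy two-out-of-three. They are stable under products with simplicial sets, and under those pushouts which are homotopy pushouts.

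\begin{defn}
Let $\cJ$ be a small set of monomorphisms in $\Pre(Q)$. A \dfn{$\cJ$-sequence} is a sequence $(X_j)_{j\le\theta}$ in $\cK$, indexed by a small ordinal, with $X_j=\rho X_j^\flat$ for $j>0$, where
\begin{enumerate}[(i)]
\item $X^\flat_{j+1}$ is either $X_j$, or a pushout of $X_j$ along $i\pp\partial_n$ for some $i\in\cJ$ and $n\ge0$;
\item $X^\flat_j=\colim_{k<j}X_k$ if $j$ is a limit ordinal.
\end{enumerate}
The composite $X_0\ra X_\theta$ is called a \dfn{$\cJ$-complex}. The sequence is \dfn{sound} if all its maps are monomorphisms and all the maps $X^\flat_j\ra X_j$ are negligible.
\end{defn}

Call a class of monomorphisms \dfn{saturated} if it is closed under pushouts and transfinite composites, and if with $K\ra L$ it contains every monomorphism of the form $K\ra L\ra L'$ with $L\ra L'$ negligible.

\begin{lemma}\label{le:sat}
\begin{enumerate}[(i)]
\item A saturated class containing the maps $i\pp\partial_n$ for $i\in\cJ$ contains the composite of every sound $\cJ$-sequence.
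\item Suppose that all $\cJ$-sequences are sound, and let $\cJ'$ be a small set of $\cJ$-complexes. Then all $\cJ'$-sequences are sound, and every $\cJ'$-complex is a $\cJ$-complex.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), the class contains each $X_j\ra X_{j+1}$. It also contains $X_j^\flat\ra X_j$ at limit ordinals, since this is a negligible monomorphism. The complex is a transfinite composite of these maps.

For (ii), call a monomorphism $K\ra L$ good if for every map $K\ra X$ with $X\in\cK$, the map $X\amalg_KL\ra\rho(X\amalg_KL)$ is negligible and $X\ra\rho(X\amalg_KL)$ is a $\cJ$-complex. Good maps form a saturated class. Only transfinite composites $K=L_0\ra L_1\ra\cdots$ need comment. There one concatenates the $\cJ$-sequences joining the objects $\rho(X\amalg_KL_j)$, and uses soundness of the concatenation at limit ordinals.

Now consider the monomorphisms $i$ such that $i\pp m$ is good for every monomorphism $m$ of simplicial sets. This class is also saturated. It is closed under pushouts and transfinite composites by the usual formulas. If $i'$ is $i$ followed by a negligible map, then $i\pp m\ra i'\pp m$ is negligible on domains and codomains, so $i'\pp m$ is a pushout of $i\pp m$ followed by a negligible map. The class contains $i\pp\partial_n$ for $i\in\cJ$, and so by (i) it contains $\cJ'$. Hence each successor step of a $\cJ'$-sequence is sound and is a $\cJ$-complex. Concatenating again takes care of the limit steps.
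\end{proof}

A \dfn{marked map} is a map $p\colon X\ra Y$ in $\cK$ together with an arrow $\phi$ of $\cC$ and a map of arrows $Hp\ra\phi$. For a monomorphism $i$ in $\Pre(Q)$ we define $i\pitchfork p$ as in section 4, using $Hi$ and $\phi$ on the right side of the square.

\begin{lemma}\label{le:fork}
Let $p$ be a marked map. If $i\pitchfork p$ for all $i\in\cJ$, then the same holds for the composite of every sound $\cJ$-sequence.
\end{lemma}

\begin{proof}
We apply (\ref{le:sat}i) to the class of all monomorphisms $i$ with $i\pitchfork p$. Since $H$ preserves pushouts along monomorphisms, a pushout of $i$ replaces both vertical maps by base changes. Following $i$ by a negligible map changes neither of them. For a transfinite composite, the left vertical map is the limit of a continuous tower of Kan fibrations. Its fibers are the homotopy limits of the earlier spaces of fillers, and the same is true in $\cC$. So the class is saturated.

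Finally, passing from $i$ to $i\pp\partial_n$ replaces each vertical map by its pullback-power with $\partial_n$. The left one remains a Kan fibration. The new fibers are the spaces of sections of the old maps over an $n$-simplex, with prescribed boundary values. A fiberwise equivalence induces an equivalence on these spaces.
\end{proof}

\begin{prop}\label{pr:soa}
Suppose that all $\cJ$-sequences are sound. Let $X\ra Y$ be a map in $\cK$, and let $HX\ra c\ra HY$ be a factorization of its image. Then there is a factorization $X\ra F\ra Y$ in $\cK$, and a map $HF\ra c$ under $HX$ and over $HY$, such that:
\begin{enumerate}[(i)]
\item $X\ra F$ is a $\cJ$-complex;
\item $i\pitchfork(F\ra Y)$ for all $i\in\cJ$, where $F\ra Y$ is marked by $c\ra HY$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose an injective fibration $\Phi\ra Y$, and a map $X\ra\Phi$ over $Y$, representing $X\ra Y\times_{h^*HY}h^*c$. For a monomorphism $i$, the fillers of a square from $i$ to $\Phi\ra Y$ form the same space as the fillers of the induced square from $Hi$ to $c\ra HY$. In particular $\Phi\ra Y$ has the right lifting property for monomorphisms inverted by $H$.

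We build a $\cJ$-sequence over $\Phi$ starting at $X$. Suppose given $X_j\ra\Phi$, and a square to it from a map $K\ra L$ of the form $i\pp\partial_n$. Put $X_{j+1}=\rho(X_j\amalg_KL)$, which maps to $Y$. Form the mapping cylinder relative to $K$,
\[ C=X_{j+1}\amalg_{K\times\Delta^1\cup L\times\{1\}}(L\times\Delta^1). \]
The map $X_j\amalg_KL\ra C$ given by $L\times\{0\}$ is a monomorphism over $Y$ which is inverted by $H$. So $X_j\amalg_KL\ra\Phi$ extends over $C$. This gives a map $X_{j+1}\ra\Phi$ extending $X_j\ra\Phi$, such that $L\ra X_{j+1}\ra\Phi$ is homotopic to the given map, relative to $K$ and over $Y$. At a limit ordinal the map $X_j^\flat\ra X_j$ is a monomorphism inverted by $H$, and again the map to $\Phi$ extends.

Treat all the squares into $X\ra\Phi$ in turn, then all the squares into the result, and so on. After a number of rounds of large enough cofinality, the colimit $F$ lies in $\cK$ and every square into $F\ra\Phi$ has been treated. The map $F\ra\Phi$ provides $HF\ra c$.

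Let $i\colon A\ra B$ be in $\cJ$, and consider
\[ \hom(B,F)\xrightarrow{\ a\ }\Sq(i,F\ra\Phi)\xrightarrow{\ b\ }\Sq(i,F\ra Y). \]
The map $b$ is a base change of $\hom(B,\Phi)\ra\Sq(i,\Phi\ra Y)$. So it is a Kan fibration whose fibers are the spaces of fillers in $\cC$. By construction, every lifting problem from $\partial_n$ to $a$ has a solution up to a homotopy which is relative to the boundary and fiberwise for $b$. Extending homotopies along $b$ one cell at a time, we find that every lifting problem from a horn inclusion to $a$ has a solution after composing with $b$. As $b$ is a Kan fibration, it follows that $ba$ is one. On fibers, $a$ is then a map of Kan complexes with the relative homotopy lifting property for all $\partial_n$, and so it is a weak equivalence.
\end{proof}

\section{Enlarging a category}

The perfect model will be a union of small categories $Q$. An orthogonality class records which colimits of $Q$ must survive in the union, and a class of presheaves on $Q^{op}$ does the same for limits. In this section we show how to enlarge $Q$ while keeping all cell sequences sound.

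\medskip

A \dfn{base} consists of a small simplicial category $Q$, a functor $h\colon Q\ra\cC$, and two sets of maps $\Mo$ and $\Ep$ which contain the identities and satisfy the following self-dual condition. For $x\ra x'$ in $\Mo$ and $w'\ra w$ in $\Ep$, the square
\[ \xymatrix{\hom(w,x)\ar[r]\ar[d]&\hom(w,x')\ar[d]\\ \hom(w',x)\ar[r]&\hom(w',x')} \]
is a pullback in which all four maps are monomorphisms. An inclusion of bases $Q\subseteq Q'$ is a full inclusion such that $h'$ extends $h$, $\Mo\subseteq\Mo'$ and $\Ep\subseteq\Ep'$. We then write $u\colon\Pre(Q')\ra\Pre(Q)$ for restriction, and $u_!$ and $u_*$ for its fully faithful adjoints.

A map of presheaves $X\ra X'$ is \dfn{tight} if for every $w'\ra w$ in $\Ep$, the square formed by $X(w)$, $X'(w)$, $X(w')$ and $X'(w')$ is a pullback of monomorphisms. Thus the maps in $y\Mo$ are tight. Call $X$ \dfn{separated} if its identity map is tight. Tight maps are closed under composition, under filtered colimits, under $-\pp\partial_n$, and under pushout along maps to separated presheaves. For the last two, note that an inclusion is tight exactly when $\Ep$ acts injectively on $X$ and takes the complement of $X$ injectively to itself.

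\begin{defn}
A \dfn{left structure} on a base is an orthogonality class $\cK$ together with a subset $I\subseteq\Mo$, such that all $yI$-sequences are sound and all $yI$-complexes are tight. It is \dfn{closed} if every $yI$-complex lies in the closure of $y\Mo$ under filtered colimits of arrows in $\Pre(Q)$. A \dfn{right structure} $(\cK^\vee,I^\vee)$ is a left structure on the opposite base.

Given $Q\subseteq Q'$, a left structure $(\cK',I')$ \dfn{extends} $(\cK,I)$ if:
\begin{enumerate}[(i)]
\item $u$ takes $\cK'$ into $\cK$;
\item $I\subseteq I'$, and $uy(i)$ is an isomorphism for $i\in I'\setminus I$;
\item in every $yI'$-sequence, $uX_j^\flat\ra uX_j$ is a reflection into $\cK$.
\end{enumerate}
\end{defn}

Identity maps in $\cK$ count as complexes, so the objects of $\cK$ are separated. For an extension, $u$ takes $yI'$-sequences to $yI$-sequences, and it follows that extensions compose. Also $\rho'u_!\colon\cK\ra\cK'$ is a simplicial left adjoint which preserves representables. So if $f$ is a map in $Q$ and $yf$ is a $yI$-complex, it remains one over $Q'$.

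Our first lemma adjoins colimits.

\begin{lemma}\label{le:close}
Let $(\cK,I)$ be a left structure on $Q$. Any small set of objects of $\cK$ lies in a full subcategory $Q'\subseteq\cK$ which is a base containing $Q$, with $h'=H$. It has a closed left structure $(\cK',I)$ extending $(\cK,I)$, for which $u\colon\cK'\ra\cK$ is an equivalence.
\end{lemma}

\begin{proof}
Let $\nu$ be a small infinite cardinal bounding the sizes of $Q$, of the given objects, of a set $\Sigma$ defining $\cK$, and of the presheaves occurring in $\Sigma$. Put $\mu=2^\nu$. In an object of $\cK$, any set of at most $\mu$ simplices lies in a subpresheaf of size at most $\mu$ which belongs to $\cK$. To see this, close it up under the unique extensions along the maps $\sigma\times\Delta^n$, using $\mu^\nu=\mu$.

Let $Q'$ consist of the representables together with representatives of all objects of $\cK$ of size at most $\mu$. Let $\Mo'$ consist of all tight maps between them, and let $\Ep'$ consist of $\Ep$ and the identities. This is a base.

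Let $\cK'$ be the essential image of $\cK$ under $u_*$, where $(u_*W)(w)=\hom(w,W)$. It is the orthogonality class defined by $u_!\Sigma$ and the maps $u_!w\ra yw$ for $w\in Q'$, and its reflection is $u_*\rho u$. We have $H'\simeq Hu$, because both functors preserve homotopy colimits and they agree on $Q'$. Thus $u$ identifies the cell sequences of $\cK'$ with those of $\cK$. As $u_*$ preserves monomorphisms, $(\cK',I)$ is a left structure extending $(\cK,I)$.

A complex $W\ra W'$ in $\cK$ is tight. Write $W'$ as the $\mu^+$-directed union of those subobjects $W'_t$ which lie in $\cK$ and have size at most $\mu$. Each map $W\cap W_t'\ra W'_t$ is isomorphic to one in $\Mo'$, and $u_*$ preserves $\mu^+$-directed unions. So the new structure is closed.
\end{proof}

The second lemma is the key step. It says that a closed left structure survives the addition of almost arbitrary objects, whatever homotopy types they are given.

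\begin{lemma}\label{le:ext}
Let $Q\subseteq Q'$ be bases, and let $(\cK,I)$ be a closed left structure on $Q$. Suppose that $uy(w)\in\cK$ for all $w\in Q'$. Let $I\subseteq I'\subseteq\Mo'$, where $uy(i)$ is an isomorphism for $i\in I'\setminus I$. Let $\cK'$ consist of the separated presheaves $X$ on $Q'$ with $uX\in\cK$. Then $(\cK',I')$ is a left structure extending $(\cK,I)$.
\end{lemma}

\begin{proof}
The class $\cK'$ contains the representables. It is defined by $u_!\Sigma$ and the codiagonals $yw\amalg_{yw'}yw\ra yw$ for $w'\ra w$ in $\Ep'$.

Call $W\in\Pre(Q)$ flat if $u_!W$ computes the derived left Kan extension, so that $H'u_!W\simeq HW$. The presheaves $yx\times S$ are flat for all simplicial sets $S$. Flatness is preserved by filtered colimits. It is also preserved by pushouts of flat presheaves along a monomorphism which $u_!$ takes to a monomorphism, and hence by attaching cells $yi\pp\partial_n$ with $i\in I$. Since $(\cK,I)$ is closed, all objects of $\cK$ are flat. We obtain two facts about any $yI$-sequence $(W_j)$:
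\begin{enumerate}[(a)]
\item The maps $u_!W_k\ra u_!W_j$ are tight over $Q'$, being iterated filtered colimits of maps in $y\Mo'$.
\item The maps $u_!W_j^\flat\ra u_!W_j$ are inverted by $H'$, since $W_j^\flat$ and $W_j$ are flat.
\end{enumerate}

Let $(X_j)$ be a $yI'$-sequence in $\cK'$, and put $W_j=uX_j$ and $W_j^\flat=uX_j^\flat$. We prove by induction on $j$ that $W_j=\rho W_j^\flat$, that $H'$ inverts $X_j^\flat\ra X_j$, and that $X_k\ra X_j$ is tight for $k<j$.

If step $j$ attaches a cell from $I'\setminus I$, then $X_{j-1}\ra X_j^\flat$ is tight and restricts to an isomorphism on $Q$. So $X_j^\flat$ already lies in $\cK'$ and there is nothing to prove. In the other cases put $W=\rho W_j^\flat$ and form the pushout
\begin{equation}\label{eq:po}
\vcenter{\xymatrix{u_!W_j^\flat\ar[r]\ar[d]&u_!W\ar[d]\\ X_j^\flat\ar[r]&P.}}
\end{equation}
Then $uP=W$, and $P$ has the same maps to objects of $\cK'$ as $X_j^\flat$ does. It suffices to show that the maps $X_k\ra P$ are tight and that (\ref{eq:po}) is a homotopy pushout. For then $P$ is separated, so $P=X_j$, and (b) completes the induction.

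Suppose step $j$ attaches a cell from $I$. Then $X_{j-1}\ra X_j^\flat$ is a pushout of the monomorphism $u_!W_{j-1}\ra u_!W_j^\flat$. Hence $X_{j-1}\ra P$ is a pushout of $u_!W_{j-1}\ra u_!W$, which is tight by (a). So $X_{j-1}\ra P$ is tight. Both of these pushouts are homotopy pushouts, and therefore so is (\ref{eq:po}).

Suppose $j$ is a limit ordinal. The maps $X_k\ra X_j^\flat$ are filtered colimits of tight maps, and by (a) so is the top map of (\ref{eq:po}). In particular the top map is a monomorphism and $X_j^\flat$ is separated. So the square is a homotopy pushout and $X_j^\flat\ra P$ is tight.
\end{proof}

\begin{lemma}\label{le:union}
Let $(Q_\alpha)$ be a small nonempty chain of bases, with left structures $(\cK_\alpha,I_\alpha)$ extending one another. Their union $Q$ has a left structure extending all of them, which is closed if they all are.
\end{lemma}

\begin{proof}
Put $I=\bigcup I_\alpha$, and let $\cK$ consist of the presheaves whose restriction to each $Q_\alpha$ lies in $\cK_\alpha$. This is an orthogonality class. We claim that in any $yI$-sequence, $X_j|Q_\alpha$ is the reflection of $X_j^\flat|Q_\alpha$. Assume this below $j$. Then for each $\alpha$ the object $\rho_\alpha(X_j^\flat|Q_\alpha)$ continues a $yI_\alpha$-sequence, so these objects are compatible under restriction. They form a presheaf in $\cK$ with the universal property of $\rho X_j^\flat$, which proves the claim.

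Tightness can be checked on each $Q_\alpha$. Every presheaf $X$ is the filtered colimit of the left Kan extensions of its restrictions $X|Q_\alpha$, both strictly and in $\cP(Q)$. The second statement gives $HX\simeq\colim H_\alpha(X|Q_\alpha)$, and hence soundness. The first gives the assertion about closedness.
\end{proof}

\section{The construction of perfect models}

We can now adjoin limits and colimits. It remains to adjoin factorizations, and then to put the steps in order.

\begin{lemma}\label{le:Z}
Let $F\ra G$ be a map in a base $Q$, and let $hF\ra c\ra hG$ be a factorization of its image. Then there is a base $Q'=Q\cup\{Z\}$ containing $Q$, and a factorization $F\ra Z\ra G$ lifting the given one, such that:
\begin{enumerate}[(i)]
\item $\hom(x,F)\cong\hom(x,Z)$ and $\hom(G,x)\cong\hom(Z,x)$ for $x\in Q$;
\item $F\ra Z$ lies in $\Mo'$ and $Z\ra G$ lies in $\Ep'$;
\item $(F\ra Z)\pitchfork(Z\ra G)$.
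\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be a small simplicial category equivalent to a full subcategory of $\cC$ which contains $c$ and the image of $h$. By \cite[4.2.4.4]{L}, the composite of $h$ with the Yoneda embedding is represented by a simplicial functor $R_1\colon Q\ra\Pre(A)$ with injectively fibrant values. Choose also a simplicial functor $R_2\colon Q\ra\sSet$ which contains $\hom(G,-)$ as a subfunctor and whose values are contractible Kan complexes. It is obtained by factoring $\hom(G,-)\ra *$ as a monomorphism followed by a trivial fibration.

Put $R=(R_1,R_2)\colon Q\ra\Pre(A)\times\sSet$. Factor $RF\ra RG$ as a cofibration $RF\ra z$ followed by a fibration. Do this so that the first component represents the given factorization through $c$, and so that the second component $z_2$ is contractible.

There is a simplicial category whose objects are maps $x_0\ra x_1$ in $Q$ together with a factorization $Rx_0\ra v\ra Rx_1$ of their image. Its simplicial sets of maps consist of strictly compatible triples. It contains $Q$ as the full subcategory of identity maps with the trivial factorization. Let $Z$ be the object given by $F\ra G$ and $z$, and let $Q'$ be the full subcategory on $Q$ and $Z$. The first component of $v$ defines the extension of $h$. Statement (i) is immediate.

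By (i), $\Sq(F\ra Z,Z\ra G)$ is the simplicial set of endomorphisms of the arrow $F\ra G$. The map to it from $\hom(Z,Z)$ is a base change of
\[ \hom(z,z)\ra\Sq(RF\ra z,\ z\ra RG). \]
This is a Kan fibration whose fibers are the derived spaces of fillers. The second components contribute contractible factors, so (iii) follows.

Add the two maps in (ii), and the identity of $Z$, to $\Mo$ and $\Ep$. In view of (i), the condition on bases reduces to the injectivity of $\hom(G,F)\ra\hom(Z,Z)$. A simplex $g$ of $\hom(G,F)$ acts on $z_2$ as the composite
\[ z_2\ra R_2G\xrightarrow{R_2g}R_2F\ra z_2. \]
The first map is a trivial fibration, hence surjective, and the last is injective. So this composite determines $R_2g$, whose value on the identity of $G$ is $g$.
\end{proof}

\subsection{Stages}
A \dfn{stage} is a base $Q$ with a closed left structure $(\cK,I)$, a right structure $(\cK^\vee,I^\vee)$, and a set $J$ of maps in $Q$, such that:
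\begin{enumerate}[(S1)]
\item every map in $J$ represents an $I^\vee$-complex in $\cK^\vee$;
\item $i\pitchfork p$ for all $i\in I$ and $p\in J$.
\end{enumerate}
An extension of stages is required to extend both structures and to enlarge $J$. Old instances of (S1) and (S2) remain true in any extension of the two structures. By Lemma~\ref{le:union} and its dual, the union of a small chain of stages is a stage.

We extend a stage by performing a \dfn{round} $Q\subseteq Q_1\subseteq Q_2\subseteq Q_3$, as follows.
\begin{enumerate}[(1)]
\item Apply the dual of (\ref{le:close}) to any chosen objects of $\cK^\vee$. This gives $Q_1$, with a closed right structure.
\item Either put $Q_2=Q_1$, or adjoin one factorization $F\ra Z\ra G$ by (\ref{le:Z}). In the second case add $F\ra Z$ to $I$ and $Z\ra G$ to $I^\vee$.
\item Extend the left structure from $Q$ to a left structure $\cK_2$ on $Q_2$, by (\ref{le:ext}).
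\item Apply (\ref{le:close}) to any chosen objects of $\cK_2$. This gives $Q_3$, with a closed left structure.
\item Extend the right structure from $Q_1$ to $Q_3$, by the dual of (\ref{le:ext}).
\end{enumerate}
The hypotheses of (\ref{le:ext}) hold in step (3). Indeed, an object of $Q_1$ restricts on $Q$ to a weighted limit of representable presheaves, and this lies in $\cK$. The object $Z$ and the map $F\ra Z$ are covered by (\ref{le:Z}i). The hypotheses also hold in step (5). For $w\in Q_3$ the functor $\hom(w,-)$ on $Q_1$ is a weighted limit of functors $\hom(q,-)$ with $q\in Q_2$. By (\ref{le:Z}i) these are representable, and $Z\ra G$ induces an isomorphism between two of them. So $Q_3$ is a stage extending $Q$.

Suppose that $w\in\cK_2$ is adjoined in step (4). For any object $x$ of any later stage, $yx$ restricts to an object of the orthogonality class on $Q_3$, and so
\begin{equation}\label{eq:persist}
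\hom(w,x)\cong\hom_{\cK_2}(w,\ yx|Q_2).
\end{equation}
In particular, if $w$ is a weighted colimit in $\cK_2$ of objects of $Q$, then it is their weighted colimit in every later stage. Dually, step (1) adjoins weighted limits permanently.

\begin{prop}\label{pr:fact}
Let $X\ra Y$ be a map in a stage, and let $hX\ra c\ra hY$ be a factorization of its image. In some extension this lifts to a factorization $X\ra Z\ra Y$ such that $Z\ra Y$ lies in $J$, and $(X\ra Z)\pitchfork p$ for every $p$ in the set $J$ of any later stage.
\end{prop}

\begin{proof}
We use two rounds. In the first we take $Q_2=Q_1$, and apply (\ref{pr:soa}) in $\cK_2$ with $\cJ=yI$. In step (4) we adjoin the resulting object $F$. We now have a stage containing $X\ra F\ra Y$, and maps $hX\ra hF\ra c\ra hY$.

For the second round, apply the dual of (\ref{pr:soa}) to $F\ra Y$ and $hF\ra c\ra hY$, with $\cJ$ the set of maps represented by $J$. This is allowed by (S1) and (\ref{le:sat}ii). Adjoin the resulting object $G$ in step (1). We obtain $F\ra G\ra Y$ and $hF\ra c\ra hG\ra hY$, where $G\ra Y$ represents the composite of a sound $J$-sequence. In step (2) adjoin $F\ra Z\ra G$ with $hZ\simeq c$. Finish the round, and add $Z\ra Y$ to $J$.

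The map $Z\ra G$ lies in $I^\vee$, and $G\ra Y$ represents an $I^\vee$-complex by (\ref{le:sat}ii). So (S1) holds. There are three new cases of (S2).
\begin{itemize}
\item Let $i$ be an old member of $I$. On the old objects, $Z\ra Y$ represents the map $yF\ra yY$, marked by $c\ra hY$. So $i\pitchfork(Z\ra Y)$ by the choice of $F$.
\item Dually, $(F\ra Z)\pitchfork p$ for every old member $p$ of $J$, by the choice of $G$.
\item By the previous case and the dual of (\ref{le:fork}), we have $(F\ra Z)\pitchfork(G\ra Y)$. Here we use that $\hom(Z,-)=\hom(G,-)$ on $Q_1$, which contains $G$. We also have $(F\ra Z)\pitchfork(Z\ra G)$ by (\ref{le:Z}iii). Composing gives $(F\ra Z)\pitchfork(Z\ra Y)$.
\end{itemize}
So we again have a stage.

Finally let $p$ lie in the set $J$ of a later stage. Restricting $yp$ to the category $Q_2$ of the first round gives a map in $\cK_2$, marked by $hp$. By (S2), Lemma~\ref{le:fork} and (\ref{eq:persist}), we have $(X\ra F)\pitchfork p$. As $F\ra Z$ lies in $I$, it follows that $(X\ra Z)\pitchfork p$.
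\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:exist}]
Start with the trivial simplicial category on one object $0$, and let $h(0)$ be initial in $\cC$. Let $\cK$ consist of the terminal presheaves, let $\cK^\vee$ consist of all presheaves, and let $I$, $I^\vee$ and $J$ be empty. This is a stage, and $0$ is initial in all its extensions. In the first round, adjoin the empty presheaf in step (1). It is terminal in all later stages, and $h$ takes it to a terminal object of $\cC$.

Continue with a chain of stages of length $\Omega$, taking unions at limit ordinals. Each stage poses at most $\Omega$ tasks: to adjoin the limit or the colimit of a small weighted diagram, or to lift a factorization as in (\ref{pr:fact}). Any one task can be carried out at any later time. Since $\Omega\cdot\Omega=\Omega$, we can arrange that every task posed by every stage is eventually carried out.

Let $\cE$ be the union of the chain, with its functor $h\colon\cE\ra\cC$ and its set of maps $J$. All the inclusions are full, so $\cE$ is locally small. Every small diagram lies in some stage, so $\cE$ has all small weighted limits and colimits.

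Call $i$ a cofibration if $i\pitchfork p$ for all $p\in J$. Call $p$ a fibration if $i\pitchfork p$ for all cofibrations $i$. Both classes are closed under retracts, and (P1) holds by definition. The maps in $J$ are fibrations, so (P2) follows from Proposition~\ref{pr:fact}.
\end{proof}

\begin{thebibliography}{RSS}

\bibitem[A]{A} K. Arakawa, \emph{On the equivalence of two approaches to multiplicative homotopy theories}, arXiv:2603.23018.

\bibitem[CH]{CH} J. D. Christensen and M. Hovey, \emph{Quillen model structures for relative homological algebra}, Math. Proc. Cambridge Philos. Soc. \textbf{133} (2002).

\bibitem[Ci]{Ci} D.-C. Cisinski, \emph{Higher categories and homotopical algebra}, Cambridge University Press, 2019.

\bibitem[D1]{D1} D. Dugger, \emph{Replacing model categories with simplicial ones}, Trans. Amer. Math. Soc. \textbf{353} (2001).

\bibitem[D2]{D2} D. Dugger, \emph{Combinatorial model categories have presentations}, Adv. Math. \textbf{164} (2001).

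\bibitem[DK]{DK} W. G. Dwyer and D. M. Kan, \emph{Function complexes in homotopical algebra}, Topology \textbf{19} (1980).

\bibitem[F]{F} P. Freyd, \emph{Concreteness}, J. Pure Appl. Algebra \textbf{3} (1973).

\bibitem[HP]{HP} Y. Harpaz and M. Prasma, \emph{The Grothendieck construction for model categories}, Adv. Math. \textbf{281} (2015).

\bibitem[Hi]{Hi} P. Hirschhorn, \emph{Model categories and their localizations}, Amer. Math. Soc., 2003.

\bibitem[Ho]{Ho} M. Hovey, \emph{Model categories}, Amer. Math. Soc., 1999.

\bibitem[J]{J} A. Joyal, \emph{Free bicomplete categories}, C. R. Math. Rep. Acad. Sci. Canada \textbf{17} (1995).

\bibitem[L]{L} J. Lurie, \emph{Higher topos theory}, Princeton University Press, 2009.

\bibitem[M1]{M1} A. Mazel-Gee, \emph{Model $\infty$-categories I: some pleasant properties of the $\infty$-category of simplicial spaces}, arXiv:1412.8411.

\bibitem[M2]{M2} A. Mazel-Gee, \emph{Model $\infty$-categories II: Quillen adjunctions}, New York J. Math. \textbf{27} (2021).

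\bibitem[M3]{M3} A. Mazel-Gee, \emph{The universality of the Rezk nerve}, Algebr. Geom. Topol. \textbf{19} (2019).

\bibitem[P]{P} D. Pavlov, \emph{Combinatorial model categories are equivalent to presentable quasicategories}, arXiv:2110.04679.

\bibitem[RR]{RR} G. Raptis and J. Rosick\'y, \emph{Small presentations of model categories and Vop\v{e}nka's principle}, Homology Homotopy Appl. \textbf{20} (2018).

\bibitem[R]{R} C. Rezk, \emph{Every homotopy theory of simplicial algebras admits a proper model}, Topology Appl. \textbf{119} (2002).

\bibitem[RSS]{RSS} C. Rezk, S. Schwede and B. Shipley, \emph{Simplicial structures on model categories and functors}, Amer. J. Math. \textbf{123} (2001).

\bibitem[Si]{Si} C. Simpson, \emph{A Giraud-type characterization of the simplicial categories associated to closed model categories as $\infty$-pretopoi}, arXiv:math/9903167.

\bibitem[Sz]{Sz} K. Szumi\l o, \emph{Two models for the homotopy theory of cocomplete homotopy theories}, arXiv:1411.0303.

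\end{thebibliography}

\end{document}
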